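\documentclass[a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}[definition]{Notation}

\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Kn}{\mathrm{K3}^{[n]}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rank}{rank}

\numberwithin{table}{section}

\begin{document}

\title[Isogenies of K3 Surfaces and Rational Maps]{Isogenies of K3 Surfaces and Chains of Dominant Rational Maps}
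\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question, going back to Shafarevich, of whether Hodge isometries between the rational transcendental lattices of K3 surfaces come from dominant rational maps. We prove that for K3 surfaces with a genus one fibration, and so for all projective K3 surfaces of Picard rank at least $5$, every such isometry is induced by a chain of dominant rational maps between K3 surfaces. In Picard rank at least $12$ two maps are enough, and one is enough if the isometry is integral. For arbitrary projective K3 surfaces we obtain a chain after passing to a suitable Hilbert scheme of points. This characterises isogeny of K3 surfaces in purely birational terms.
\end{abstract}

\maketitle

\section{Introduction}

An isogeny between complex projective K3 surfaces $X$ and $Y$ is an isomorphism of rational Hodge structures $T(X)_{\bQ} \to T(Y)_{\bQ}$ which preserves the intersection forms, where $T(X)$ denotes the transcendental lattice. An isomorphism which instead multiplies the form by a constant $d$ is called a Hodge similarity of multiplier $d$.

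A dominant rational map $X \dashrightarrow Y$ of degree $d$ gives rise, by pull-back, to a Hodge similarity of multiplier $d$. If $d$ is a square, this can be rescaled to an isogeny. By analogy with abelian varieties, Shafarevich \cite{Sha71} asked about the converse. In the formulation of \cite{Ma13}, the problem is whether the existence of a Hodge similarity implies that of a dominant rational map.

The weaker problem of finding an algebraic cycle is by now well understood. Isogenies were shown to be algebraic by Mukai \cite{Muk87} in Picard rank at least $11$, by Nikulin \cite{Nik87} for surfaces with a genus one fibration, and by Buskin \cite{Bus19} and Huybrechts \cite{Huy19} in general. Markman \cite{Mar24} extended this to hyperk\"ahler manifolds of $\Kn$-type, and a recent preprint \cite{Ope26} announces the Hodge conjecture for all products of K3 surfaces. The cycles used by Mukai and his successors come from characteristic classes of sheaves, and do not exhibit any maps.

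Much less is known about maps. Shafarevich's problem has a positive answer in Picard ranks $20$ and $19$, by work of Inose, Shioda and Nikulin \cite{SI77,Ino78,Nik91}. Ma \cite{Ma13} solved it whenever $Y$ is dominated by a Kummer surface, which forces the Picard rank to be at least $17$. Nikulin \cite{Nik91} also studied compositions of double covers; these exist only in Picard rank at least $9$, and alter the transcendental lattice only at the prime $2$. This leaves the following basic question. Is the relation of isogeny generated by dominant rational maps?
\smallskip

We show that the answer is yes for every K3 surface with a genus one fibration, and hence for every projective K3 surface of Picard rank at least $5$. Any isogeny between two such surfaces is induced by a chain
\[X \dashrightarrow J_0 \dashleftarrow Z_1 \dashrightarrow J_1 \dashleftarrow \cdots \dashrightarrow J_k \dashleftarrow Y\]
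of dominant rational maps of square degree between K3 surfaces, with $k \leq 20$. The chain can often be made much shorter. If $X$ has an elliptic fibration with a section, then every isogeny taking $T(X)$ into $T(Y)$ is induced by a \emph{single} map $X \dashrightarrow Y$. In Picard rank at least $12$, any finite collection of isogenous K3 surfaces is dominated by one K3 surface.

An arbitrary projective K3 surface $X$ need not have a genus one fibration, but for suitable $n$ its Hilbert scheme $X^{[n]}$ has an isotropic divisor class, and this is all that our argument needs. We deduce that \emph{every} isogeny of projective K3 surfaces is induced by a chain of dominant rational maps joining $X^{[n]}$ to $Y^{[n]}$ through manifolds of $\Kn$-type.

These results do not decide Shafarevich's problem in its strongest form, which asks for a single map and allows any multiplier; among non-square multipliers we treat only $2$, $3$ and $6$, in large Picard rank. Nor do we decide whether Hilbert schemes are really necessary when there is no genus one fibration. The strongest form is expected to be false. It would give every projective K3 surface a rational self-map of degree greater than one, and Chen \cite{Che10} has argued that a very general K3 surface has none. The existence of such self-maps is, however, still listed as open in \cite[Problem 8]{EHKMPS26}.
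\smallskip

Our proof combines two known ideas. The first is that fibrewise multiplication by an integer maps one twist of an abelian fibration to another; on K3 surfaces these maps were exploited by Bogomolov and Tschinkel \cite{BT00}. We realise the twists as the degenerate twistor deformations of Verbitsky \cite{Ver15}, which are the Tate-Shafarevich twists of \cite{Mar14,AR21}. In this description the effect of multiplication on periods can be read off directly. The second idea, taken from \cite{Bus19,Huy19}, is to factor a rational isometry into reflections. The link between them is that each reflection is realised by a manifold with two isotropic classes, which dominates the two corresponding fibrations with section.
\smallskip

The paper is organised in three further sections. Section \ref{sec:background} collects the lattice theory and the Torelli theorems that we use, and explains how a chain of rational maps acts on transcendental lattices.

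Section \ref{sec:fibrations} is concerned with Lagrangian fibrations. It leads up to our first main result (Theorem \ref{thm:jacobian}), which says that a projective manifold with an isotropic divisor class dominates a fibration with a rational section, and computes the effect on periods.

In Section \ref{sec:constructions} we use this to prove our second main result (Theorem \ref{thm:main}), which constructs the chains described above in all dimensions at once. We then derive the statements about K3 surfaces, which are listed in Table \ref{tab:results}.

\section{Background on K3 surfaces and their Hilbert schemes}\label{sec:background}

\subsection{Lattice theory}

We write $U$ for the hyperbolic plane and $E_8$ for the negative definite root lattice of that name. All bilinear forms are denoted by $\langle\ ,\ \rangle$.

\begin{notation}\label{not:n}
Throughout the paper, $n$ is a positive integer such that either $n=1$ or $n-1$ is squarefree.
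\begin{itemize}
\item If $n=1$, we set $\Lambda_0 := U^{2} \oplus E_8^{2}$ and $h := 0$.
\item If $n \geq 2$, we set $\Lambda_0 := U^{3} \oplus E_8^{2}$ and fix $h \in \Lambda_0$ with $\langle h,h\rangle = 2n-2$.
\end{itemize}
\end{notation}

For $n \geq 2$, the assumption on $n$ ensures that every vector of square $2n-2$ in an even lattice is primitive. In an even unimodular lattice containing $U^2$, any two such vectors therefore differ by an isometry; see \cite[Chapter 14]{Huy16}.

Let $\ell$ be a primitive isotropic vector in an even unimodular lattice $\Lambda$. Then $\ell$ lies in a direct summand $U$, whose complement maps isomorphically onto $\ell^{\perp}/\bZ\ell$. For $b \in \ell^{\perp} \otimes \bQ$, the \emph{Eichler transvection}
\[E_b(x) := x + \langle x,b\rangle \ell - \langle x,\ell\rangle b - \tfrac{1}{2}\langle b,b\rangle\langle x,\ell\rangle \ell\]
is an isometry of $\Lambda \otimes \bQ$, and it preserves $\Lambda$ if $b \in \ell^{\perp}$. It fixes $\ell$ and satisfies
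\begin{equation}\label{eq:eichler}
E_b(x) = x + \langle x,b\rangle \ell \quad \text{for } x \in \ell^{\perp} \otimes \bC.
\end{equation}

The next lemma gathers some consequences of Nikulin's theory of discriminant forms. It will only be needed in Section \ref{sec:integral}.

\begin{lemma}\label{lem:nikulin}
Let $T$ be a nondegenerate even lattice of signature $(2,r)$.
\begin{enumerate}
\item If $\rank(T) \leq 10$, then $T$ embeds primitively into $U^2 \oplus E_8^2$.
\item If $T$ embeds primitively into $U^2 \oplus E_8^2$, then so does every even lattice $T'$ containing $T$ with finite index.
\item If $T$ embeds primitively into $U^2 \oplus E_8^2$, then any two primitive embeddings of $T$ into $U^3 \oplus E_8^2$ differ by an isometry of $U^3 \oplus E_8^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is a case of \cite[Theorem 1.12.4]{Nik79}. For the other parts, let $K$ be the orthogonal complement of $T$ in $U^2 \oplus E_8^2$. The discriminant forms of $T$ and $K$ are anti-isometric.

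Under this anti-isometry, the isotropic subgroup $T'/T$ determines an even overlattice $K'$ of $K$, and the discriminant forms of $T'$ and $K'$ are again anti-isometric. Gluing $T'$ to $K'$ gives an even unimodular lattice of signature $(2,18)$ in which $T'$ is primitive. This proves (2).

Finally, the discriminant group of $T$ is generated by $\rank(K) = 20 - \rank(T)$ elements. We also have $2 < 3$ and $r < 19$, so (3) follows from \cite[Theorem 1.14.4]{Nik79}.
\end{proof}

\subsection{Periods and Torelli theorems}

A manifold of \emph{$\Kn$-type} is a compact K\"ahler manifold $X$ which is deformation equivalent to the Hilbert scheme of $n$ points on a K3 surface. When $n = 1$ this is just a K3 surface, and a reader who is only interested in surfaces may take $n=1$ everywhere.

We equip $H^2(X,\bZ)$ with the Beauville-Bogomolov form, which is the intersection form if $n=1$. It satisfies the Fujiki relation $\int_X x^{2n} = c_n \langle x,x\rangle^n$, where $c_n > 0$ depends only on $n$. We use the same symbol $\sigma$ for a holomorphic symplectic form and for its class. It will be important that $\sigma$ is a vector, and is not taken up to scale.

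The transcendental lattice $T(X)$ is the smallest primitive sublattice of $H^2(X,\bZ)$ whose complexification contains $\sigma$. In particular, \emph{a $\bQ$-linear map defined on $T(X)_{\bQ}$ is determined by its value on $\sigma$}. If $X$ is projective, then $T(X)$ is nondegenerate and is the orthogonal complement of $\NS(X)$. We write $\rho(X)$ for the rank of $\NS(X)$.

For $n \geq 2$, Markman \cite[Section 9]{Mar11} attaches to $X$ a lattice $\Lambda_X \cong U \oplus \Lambda_0$ and a vector $v_X \in \Lambda_X$ of square $2n-2$, defined up to sign, such that $H^2(X,\bZ) = v_X^{\perp}$. For $n=1$ we set $\Lambda_X := H^2(X,\bZ)$ and $v_X := 0$. These data are preserved by parallel transport.

If $n \geq 2$ and $X$ is a moduli space of stable sheaves with Mukai vector $v$ on a K3 surface $S$, then $v_X = v$ and $\Lambda_X$ is the Mukai lattice $H^*(S,\bZ)$, with its usual Hodge structure and the pairing
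\[\langle (r,c,s),(r',c',s')\rangle = c\cdot c' - rs' - r's.\]
This includes the case $X = S^{[n]}$, where $v = (1,0,1-n)$.

\begin{theorem}\label{thm:torelli}
The following statements hold for manifolds of $\Kn$-type.
\begin{enumerate}
\item Let $\sigma \in (U \oplus \Lambda_0) \otimes \bC$ satisfy $\langle \sigma,h\rangle = \langle \sigma,\sigma\rangle = 0$ and $\langle \sigma,\overline{\sigma}\rangle > 0$. Then there is a manifold $X$ and an isometry $\Lambda_X \cong U \oplus \Lambda_0$ which takes $v_X$ to $h$ and a symplectic form to $\sigma$.
\item $X$ is projective if and only if $\NS(X)$ contains a class of positive square.
\item Let $X$ and $Y$ be projective, with symplectic forms $\sigma_X$ and $\sigma_Y$. If some isometry $\Lambda_X \to \Lambda_Y$ takes $v_X$ to $\pm v_Y$ and $\sigma_X$ to $\sigma_Y$, then there is a birational map $f \colon X \dashrightarrow Y$ with $f^*\sigma_Y = \pm \sigma_X$.
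\end{enumerate}
\end{theorem}

For $n=1$ these are classical; see \cite{Huy16}. For $n \geq 2$, parts (1) and (2) are the surjectivity of the period map and the projectivity criterion of Huybrechts \cite{Huy99}. Part (3) is Markman's form of Verbitsky's Torelli theorem \cite{Ver13}. Indeed, up to sign, the given isometry restricts to a parallel transport operator on $H^2$ by \cite[Theorem 9.8]{Mar11}. By \cite[Theorem 1.6]{Mar11}, this operator differs from one induced by a birational map by reflections in divisor classes, and these reflections fix the symplectic form.

\subsection{Rational maps and isogenies}

We define isogenies and Hodge similarities between projective manifolds of $\Kn$-type exactly as for K3 surfaces.

\begin{lemma}\label{lem:pullback}
Let $f \colon X \dashrightarrow Y$ be a dominant rational map between projective manifolds of $\Kn$-type. Then $f^*$ maps $T(Y)$ into $T(X)$, and defines a Hodge similarity whose multiplier $d > 0$ satisfies $d^n = \deg(f)$.
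\end{lemma}

\begin{proof}
Resolve $f$ by a birational morphism $p \colon W \to X$ and a morphism $q \colon W \to Y$, with $W$ smooth. The group $H^2(W,\bZ)$ is the direct sum of $p^*H^2(X,\bZ)$ and a group spanned by exceptional divisors. As $q^*\sigma_Y$ is a nonzero multiple of $p^*\sigma_X$, the minimality of the transcendental lattices gives $q^*T(Y)_{\bQ} = p^*T(X)_{\bQ}$. So $q^*y = p^*f^*y$ and $f^*y \in T(X)$ for all $y \in T(Y)$.

The Fujiki relation now gives $\langle f^*y,f^*y\rangle^n = \deg(f)\langle y,y\rangle^n$. The two quadratic forms are therefore proportional, and evaluating them on $\sigma_Y + \overline{\sigma}_Y$ shows that the ratio is positive.
\end{proof}

\begin{definition}
A \emph{chain} from $X$ to $Y$ is a sequence $X = X_0, X_1,\ldots,X_r = Y$ of projective manifolds of $\Kn$-type, together with a dominant rational map $f_i$ between $X_{i-1}$ and $X_i$, in either direction, for each $i$. Composing the maps $f_i^*$ or their inverses gives a Hodge similarity $T(X)_{\bQ} \to T(Y)_{\bQ}$. We say that the chain \emph{induces} every nonzero rational multiple of this similarity.
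\end{definition}

By Lemma \ref{lem:pullback}, a chain in which every degree is a $2n$-th power induces an isogeny. Our aim is to prove the converse.

\section{Lagrangian fibrations}\label{sec:fibrations}

\subsection{Background}

By a \emph{Jacobian fibration} we mean a projective manifold $J$ of $\Kn$-type with a surjective morphism $\pi \colon J \to \bP^n$ which has a rational section, and whose general fibre is a Lagrangian abelian variety. For $n=1$ this is an elliptic K3 surface with a section. The \emph{class} of the fibration is the isotropic vector $\ell = c_1(\pi^*\calO(1))$.

\begin{definition}\label{def:reduced}
A \emph{reduced period} is a vector $\tau \in \Lambda_0 \otimes \bC$ which satisfies $\langle \tau,h\rangle = \langle \tau,\tau\rangle = 0$ and $\langle \tau,\overline{\tau}\rangle > 0$.

Let $X$ be of $\Kn$-type, let $\sigma$ be a symplectic form on $X$, and let $\ell \in \NS(X)$ be primitive and isotropic. We say that $(X,\sigma,\ell)$ \emph{has reduced period $\tau$} if there is an isometry $\ell^{\perp}/\bZ\ell \to \Lambda_0$ taking the class of $\pm v_X$ to $h$ and the class of $\sigma$ to $\tau$. Here, and from now on, $\ell^{\perp}$ is taken inside $\Lambda_X$.
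\end{definition}

Every triple $(X,\sigma,\ell)$ has a reduced period. Indeed, $\ell^{\perp}/\bZ\ell$ is even and unimodular of the same signature as $\Lambda_0$, and for $n \geq 2$ the class of $v_X$ can be moved to $h$ by the remark following Notation \ref{not:n}. The following converse is essentially contained in \cite{Mar14}; we include a proof because we need it for all periods.

\begin{lemma}\label{lem:existence}
For every reduced period $\tau$, there is a Jacobian fibration $J$, with primitive class $\ell$ and a symplectic form $\sigma$, such that $(J,\sigma,\ell)$ has reduced period $\tau$. If $n=1$, we may arrange that $H^2(J,\bZ) = U \oplus \Lambda_0$, with $\ell \in U$ and $\sigma = \tau$.
\end{lemma}

\begin{proof}
Suppose first that $n=1$. By Theorem \ref{thm:torelli}, there is a projective K3 surface $J$ with $H^2(J,\bZ) \cong U \oplus \Lambda_0$ and symplectic form $\tau$. Let $\ell,m$ be isotropic generators of $U$ with $\langle \ell,m\rangle = 1$. After composing the identification with a sign and with reflections in $(-2)$-curves, we may assume that $\ell$ is nef. It is then the fibre class of a genus one fibration. The divisor class $m$ has degree one on the generic fibre, so there is a section.

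Now let $n \geq 2$. There is a projective K3 surface $S$ with $H^2(S,\bZ) \cong \Lambda_0$ and symplectic form $\tau$. As before, we may assume that $h$ is the class of a nef divisor $H$. By \cite{SD74} there are two possibilities.
\begin{itemize}
\item The system $|H| \cong \bP^n$ is base point free, and its general member $C$ is a smooth connected curve of genus $n$. Let $J$ be the moduli space of stable sheaves with Mukai vector $v = (0,H,1-n)$, for a generic polarisation. This is a projective manifold of $\Kn$-type, and the support map $J \to |H|$ is a Lagrangian fibration with class $\ell = \pm(0,0,1)$; see \cite[Sections 3 and 11]{BM14}. A rational section is given by $C \mapsto \calO_C$. We have $\ell^{\perp}/\bZ\ell = H^2(S,\bZ)$, and the class of $v$ is $H$.
\item We have $H = nF + C$, where $F$ is the fibre of an elliptic fibration and $C$ is a section. Let $J = S^{[n]}$, with its fibration over the $n$-th symmetric power $\bP^n$ of $\bP^1$. This has class $\ell = \pm(0,F,0)$, and $C^{[n]}$ is a section. Let $P$ be the orthogonal complement of $F$ and $C$ in $H^2(S,\bZ)$. Then
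\[\ell^{\perp}/\bZ\ell = H^0(S,\bZ) \oplus H^4(S,\bZ) \oplus P.\]
Map this to $H^2(S,\bZ)$ by the identity on $P$, together with $(1,0,0) \mapsto F + C$ and $(0,0,-1) \mapsto F$. This is an isometry which fixes $\tau$ and takes $v = (1,0,1-n)$ to $H$.
\end{itemize}
In both cases $J$ has the required reduced period.
\end{proof}

\subsection{Twists and multiplication maps}\label{sec:twists}

Fix a Jacobian fibration $\pi \colon J \to \bP^n$ with primitive class $\ell$ and symplectic form $\sigma$. Let $\eta$ be the Fubini-Study form on $\bP^n$, scaled so that $\pi^*\eta$ represents $\ell$. For $t \in \bC$ define a closed complex $2$-form
\[\sigma_t := \sigma + t\,\pi^*\eta.\]
Verbitsky \cite{Ver15} showed that $\sigma_t$ is a holomorphic symplectic form for a new complex structure on the underlying manifold. We recall the reason, since we will need the local charts.

Let $z_1,\ldots,z_n$ be coordinates on an affine chart $B \subset \bP^n$, and define holomorphic vector fields $\xi_j$ on $\pi^{-1}(B)$ by $\sigma(\xi_j,\cdot) = \pi^*dz_j$. Because the fibration is Lagrangian, these fields commute and annihilate the functions $z_i \circ \pi$. Because $\pi$ is proper, they are complete. They therefore define a holomorphic action
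\[a \colon \bC^n \times \pi^{-1}(B) \longrightarrow \pi^{-1}(B), \qquad a(w,x) = \exp\Big(\sum_j w_j\xi_j\Big)x.\]
Each flow preserves $\sigma$, and the contraction of $a^*\sigma$ with $\partial/\partial w_j$ is $dz_j$. Hence $a^*\sigma = \sigma + \sum_j dw_j \wedge dz_j$.

For a smooth $(1,0)$-form $\theta = \sum_j w_j(z)\,dz_j$ on $B$, let $\Phi_{\theta}(x) := a(w(\pi(x)),x)$. This is a diffeomorphism of $\pi^{-1}(B)$ over $B$. It acts by a translation on each smooth fibre, and by the formula above
\[\Phi_{\theta}^*\sigma = \sigma + \pi^*d\theta.\]
Choose $\theta$ with $d\theta = \eta$, which is possible because $\eta$ has a potential on $B$. Then $\Phi_{t\theta}^*\sigma = \sigma_t$. Pulling back the complex structure of $J$ by $\Phi_{t\theta}$, we obtain a complex structure whose antiholomorphic tangent space is the kernel of $\sigma_t$. This description does not involve $B$ or $\theta$, so these structures glue.

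\begin{definition}
The \emph{twist} $J_t$ is the resulting compact complex manifold.
\end{definition}

By construction, $\Phi_{t\theta}$ is a biholomorphism from the part of $J_t$ over $B$ to the part of $J$ over $B$. Two choices of $\theta$ differ by a holomorphic form, so the $J_t$ make up a holomorphic family over $\bC$.

Every $J_t$ is K\"ahler. For $n=1$ this holds because $J_t$ is a K3 surface. For $n \geq 2$ it is the theorem of Soldatenkov and Verbitsky \cite{SV24} that all degenerate twistor deformations of a compact K\"ahler holomorphic symplectic manifold are K\"ahler. Thus $J_t$ is of $\Kn$-type, and parallel transport gives
\begin{equation}\label{eq:period}
\Lambda_{J_t} = \Lambda_J, \qquad v_{J_t} = v_J, \qquad \sigma_t = \sigma + t\ell.
\end{equation}

\begin{lemma}\label{lem:multiplication}
For every integer $N \geq 1$ and every $t \in \bC$, there is a dominant meromorphic map $\mu \colon J_t \dashrightarrow J_{Nt}$ of degree $N^{2n}$ with $\mu^*\sigma_{Nt} = N\sigma_t$.
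\end{lemma}

\begin{proof}
Over a dense Zariski open subset $V \subset \bP^n$, the rational section makes $\pi$ into an abelian scheme. Let $\mu$ be multiplication by $N$ on $\pi^{-1}(V)$. This is a rational self-map of $J$ of degree $N^{2n}$, so $\mu^*\sigma = c\sigma$ for some constant $c$. The fields $\xi_j$ are translation invariant on the fibres, so the differential of $\mu$ takes $\xi_j$ to $N\xi_j$. Contracting $\mu^*\sigma = c\sigma$ with $\xi_j$ gives $c = N$. Since $\pi \circ \mu = \pi$, we find
\[\mu^*\sigma_{Nt} = N\sigma + Nt\,\pi^*\eta = N\sigma_t.\]

We claim that the same map of underlying sets is meromorphic from $J_t$ to $J_{Nt}$. This is local on $\bP^n$. As $\mu$ is a homomorphism on the fibres, over $B \cap V$ we have
\[\Phi_{Nt\theta} \circ \mu \circ \Phi_{t\theta}^{-1} = \mu.\]
So in the charts $\Phi_{t\theta}$ and $\Phi_{Nt\theta}$, which are defined over the whole of $B$, our map is the original rational self-map of $J$. This proves the claim.
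\end{proof}

\begin{proposition}\label{prop:twist}
Let $b \in \Lambda_J \otimes \bQ$ be orthogonal to $\ell$ and $v_J$, let $N \geq 1$ be an integer with $Nb \in \Lambda_J$, and let $t = \langle \sigma,b\rangle$. Then $J_t$ is projective, and there is a dominant rational map $f \colon J_t \dashrightarrow J$ of degree $N^{2n}$ with $f^*\sigma = \pm N\sigma_t$.
\end{proposition}

\begin{proof}
By \eqref{eq:eichler} and \eqref{eq:period}, the transvections $E_b$ and $E_{Nb}$ fix $v_J$ and take $\sigma$ to $\sigma_t$ and $\sigma_{Nt}$ respectively. They therefore take an ample class on $J$ to rational $(1,1)$-classes of positive square on $J_t$ and $J_{Nt}$. Both twists are thus projective by Theorem \ref{thm:torelli}(2), and the map $\mu$ of Lemma \ref{lem:multiplication} is rational.

As $E_{Nb}$ is integral, Theorem \ref{thm:torelli}(3) gives a birational map $J_{Nt} \dashrightarrow J$ which pulls $\sigma$ back to $\pm\sigma_{Nt}$. We take $f$ to be its composition with $\mu$.
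\end{proof}

\subsection{Mapping to a Jacobian fibration}

We can now prove our first main result. The class $\ell_X$ in its statement is not required to be nef.

\begin{theorem}\label{thm:jacobian}
Let $X$ be a projective manifold of $\Kn$-type with symplectic form $\sigma_X$, and let $\ell_X \in \NS(X)$ be primitive and isotropic. Let $J$ be a Jacobian fibration with primitive class $\ell$ and symplectic form $\sigma$. Suppose that $(X,\sigma_X,\ell_X)$ and $(J,\sigma,\ell)$ have a reduced period in common. Then, for some integer $N \geq 1$, there is a dominant rational map $f \colon X \dashrightarrow J$ of degree $N^{2n}$ with $f^*\sigma = \pm N\sigma_X$.
\end{theorem}

\begin{proof}
For a suitable choice of the sign of $v_X$, there is an isometry $\ell_X^{\perp}/\bZ\ell_X \to \ell^{\perp}/\bZ\ell$ which matches the class of $v_X$ with that of $v_J$, and the class of $\sigma_X$ with that of $\sigma$. Splitting off a copy of $U$ on each side, we lift it to an isometry $g \colon \Lambda_X \to \Lambda_J$ with $g(\ell_X) = \ell$.

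We have $g(v_X) = v_J + c\ell$ for some $c \in \bZ$, with $c = 0$ if $n=1$. If $n \geq 2$, the class of $v_J$ is primitive in the unimodular lattice $\ell^{\perp}/\bZ\ell$, so there is a vector $\beta \in \ell^{\perp}$ with $\langle v_J,\beta\rangle = -c$. Replacing $g$ by $E_{\beta} \circ g$, we may assume in all cases that
\[g(v_X) = v_J \quad \text{and} \quad g(\sigma_X) = \sigma + t\ell\]
for some $t \in \bC$.

It remains to show that $t$ has the form required by Proposition \ref{prop:twist}. By the Hodge index theorem, an ample class is not orthogonal to any nonzero isotropic divisor class. We may therefore choose $A_X \in \NS(X)_{\bQ}$ and $A \in \NS(J)_{\bQ}$ with $\langle A_X,\ell_X\rangle = \langle A,\ell\rangle = 1$. The vector $b := A - g(A_X)$ is orthogonal to $\ell$ and to $v_J$. Moreover,
\[0 = \langle \sigma_X,A_X\rangle = \langle \sigma + t\ell, A - b\rangle = t - \langle \sigma,b\rangle.\]

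Proposition \ref{prop:twist} now shows that $J_t$ is projective and provides a map $J_t \dashrightarrow J$. By \eqref{eq:period} and Theorem \ref{thm:torelli}(3), applied to $g$, there is a birational map $X \dashrightarrow J_t$ which pulls $\sigma_t$ back to $\pm\sigma_X$. The composition has the stated properties.
\end{proof}

\section{Constructions}\label{sec:constructions}

Theorem \ref{thm:jacobian} relates manifolds which share a reduced period. By using more than one isotropic class we can also change the reduced period, and this leads to our second main result. Recall that $n=1$ or $n-1$ is squarefree.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be projective manifolds of $\Kn$-type, and assume that $\NS(X)$ contains a nonzero isotropic class. Then every isogeny $\varphi \colon T(X)_{\bQ} \to T(Y)_{\bQ}$ is induced by a chain
\[X \dashrightarrow J_0 \dashleftarrow Z_1 \dashrightarrow J_1 \dashleftarrow \cdots \dashleftarrow Z_k \dashrightarrow J_k \dashleftarrow Y\]
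in which $J_0,\ldots,J_k$ are Jacobian fibrations and every degree is a $2n$-th power. One may take $k \leq 20$ if $n=1$, and $k \leq 21$ in general.
\end{theorem}

The proof occupies Sections \ref{sec:reflection} and \ref{sec:arbitrary}, in which integer subscripts on $J$ only index the terms of the chain. Table \ref{tab:results} lists the resulting statements about a Hodge similarity $\varphi \colon T(X)_{\bQ} \to T(Y)_{\bQ}$ between projective K3 surfaces, and says where each of them is proved.

\begin{table}[ht]
\begin{tabular}{|c|c|c|c|}
\hline
Hypothesis & Multiplier & $\varphi$ is induced by & Section \\
\hline
None & $1$ & a chain from $X^{[n]}$ to $Y^{[n]}$ & \ref{sec:arbitrary} \\
$X$ has a genus one fibration & $1$ & a chain of K3 surfaces & \ref{sec:arbitrary} \\
$\rho(X) \geq 12$ & $1$ & $X \dashleftarrow Z \dashrightarrow Y$ & \ref{sec:integral} \\
$U \subset \NS(X)$, $\varphi$ integral & $1$ & $X \dashrightarrow Y$ & \ref{sec:integral} \\
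$\rho(X) \geq 11$ & $2$ & a chain of K3 surfaces & \ref{sec:multipliers} \\
$\rho(X) \geq 15$ & $3$, $6$ & a chain of K3 surfaces & \ref{sec:multipliers} \\
\hline
\end{tabular}
\medskip
\caption{Hodge similarities of K3 surfaces which are realised by dominant rational maps.}
\label{tab:results}
\end{table}

\subsection{A single reflection}\label{sec:reflection}

Let $b \in \Lambda_0$ be orthogonal to $h$, with $\langle b,b\rangle = 2r \neq 0$. The reflection
\[s_b(x) := x - \frac{\langle x,b\rangle}{r}\,b\]
is an isometry of $\Lambda_0 \otimes \bQ$ which fixes $h$, so it takes reduced periods to reduced periods.

\begin{lemma}\label{lem:reflection}
Let $\tau$ be a reduced period. There is a projective manifold $Z$ of $\Kn$-type, with a symplectic form $\sigma$ and primitive isotropic classes $\ell,\ell' \in \NS(Z)$, such that $(Z,\sigma,\ell)$ has reduced period $\tau$ and $(Z,\sigma,\ell')$ has reduced period $s_b(\tau)$.
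\end{lemma}

\begin{proof}
Let $\ell,m$ be isotropic generators of $U$ with $\langle \ell,m\rangle = 1$. Set
\[t := -\frac{\langle \tau,b\rangle}{r}, \qquad \sigma := \tau + t\ell, \qquad \ell' := b - \ell + rm.\]
By Theorem \ref{thm:torelli}(1), there is a manifold $Z$ with $\Lambda_Z = U \oplus \Lambda_0$, with $v_Z = h$, and with symplectic form $\sigma$. We compute
\[\langle \ell',\ell'\rangle = 2r - 2r = 0, \qquad \langle \ell',h\rangle = 0, \qquad \langle \ell',\sigma\rangle = \langle \tau,b\rangle + tr = 0.\]
So $\ell$ and $\ell'$ are isotropic classes in $\NS(Z)$, and $\ell'$ is primitive because $\langle \ell',m\rangle = -1$. As $\langle \ell,\ell'\rangle = r \neq 0$, one of the classes $\ell \pm \ell'$ has positive square, and $Z$ is projective. It is clear that $(Z,\sigma,\ell)$ has reduced period $\tau$.

The vectors $\ell'$ and $m$ span a hyperbolic plane. The formula $j(x) := x + \langle x,b\rangle m$ defines an isometric embedding of $\Lambda_0$ into its orthogonal complement, which is onto because both lattices are unimodular of the same rank. Thus $j$ induces an isometry from $\Lambda_0$ to $(\ell')^{\perp}/\bZ\ell'$. We have $j(h) = h$. Since $s_b(\tau) = \tau + tb$ and $\langle s_b(\tau),b\rangle = tr$, we also have
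\[j(s_b(\tau)) = \tau + tb + trm = \sigma + t\ell'.\]
Hence $(Z,\sigma,\ell')$ has reduced period $s_b(\tau)$.
\end{proof}

\subsection{Arbitrary isogenies}\label{sec:arbitrary}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Witt's cancellation theorem, the existence of $\varphi$ implies that $\NS(X)_{\bQ}$ and $\NS(Y)_{\bQ}$ are isometric. We may therefore choose primitive isotropic classes $\ell_X \in \NS(X)$ and $\ell_Y \in \NS(Y)$. Choose also a symplectic form $\sigma_X$, and set $\sigma_Y := \varphi(\sigma_X)$. Let $\tau$ and $\tau'$ be reduced periods of $(X,\sigma_X,\ell_X)$ and $(Y,\sigma_Y,\ell_Y)$.

Let $V$ be the orthogonal complement of $h$ in $\Lambda_0 \otimes \bQ$. This is a nondegenerate quadratic space, of dimension $20$ if $n=1$ and $21$ otherwise. As $T(X)$ is nondegenerate and lies in $\ell_X^{\perp}$, the projection to $\ell_X^{\perp}/\bZ\ell_X$ gives an isometric embedding $T(X)_{\bQ} \hookrightarrow V$ taking $\sigma_X$ to $\tau$. In the same way $T(Y)_{\bQ}$ embeds into $V$, with $\sigma_Y$ mapping to $\tau'$.

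By Witt's extension theorem, $\varphi$ extends to an isometry of $V$, which takes $\tau$ to $\tau'$. By the Cartan-Dieudonn\'e theorem, this isometry is a product of reflections $s_{b_k} \circ \cdots \circ s_{b_1}$ with $k \leq \dim(V)$. After rescaling, we may assume that each $b_i$ lies in $\Lambda_0 \cap V$. Define reduced periods by $\tau_0 := \tau$ and $\tau_i := s_{b_i}(\tau_{i-1})$, so that $\tau_k = \tau'$.

For each $0 \leq i \leq k$, use Lemma \ref{lem:existence} to choose a Jacobian fibration $J_i$, with a symplectic form, having reduced period $\tau_i$. For $1 \leq i \leq k$, let $Z_i$ be the manifold, with its symplectic form, which Lemma \ref{lem:reflection} associates to $\tau_{i-1}$ and $b_i$. Theorem \ref{thm:jacobian} provides dominant rational maps
\[X \dashrightarrow J_0, \qquad Z_i \dashrightarrow J_{i-1}, \qquad Z_i \dashrightarrow J_i, \qquad Y \dashrightarrow J_k.\]
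Their degrees are $2n$-th powers, and each of them pulls the chosen form on its target back to a nonzero integer multiple of the chosen form on its source.

The similarity defined by this chain therefore takes $\sigma_X$ to $c\,\sigma_Y$ for some nonzero $c \in \bQ$. It agrees with $c\,\varphi$ on $\sigma_X$, and hence on all of $T(X)_{\bQ}$.
\end{proof}

A projective K3 surface has a genus one fibration if and only if it has a nonzero isotropic divisor class. By Meyer's theorem this is automatic in Picard rank at least $5$; see \cite[Chapter 11]{Huy16}. Combining the case $n=1$ of Theorem \ref{thm:main} with Lemma \ref{lem:pullback} gives the following.

\begin{corollary}\label{cor:elliptic}
Let $X$ and $Y$ be projective K3 surfaces, and assume that $X$ has a genus one fibration. Then $X$ and $Y$ are isogenous if and only if they are joined by a chain of dominant rational maps of square degree between K3 surfaces. Every isogeny is induced by such a chain.
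\end{corollary}

The hypothesis on $X$ can be removed by passing to higher dimension. We use the standard identification $H^2(X^{[n]},\bZ) = H^2(X,\bZ) \oplus \bZ\delta$, where $\delta$ is a divisor class of square $2-2n$. It identifies $T(X^{[n]})$ with $T(X)$.

\begin{corollary}\label{cor:hilbert}
Let $X$ and $Y$ be any projective K3 surfaces. Let $D$ be an ample divisor on $X$, write $D^2 = 2ea^2$ with $e$ squarefree, and set $n = e+1$. Then $X$ and $Y$ are isogenous if and only if $X^{[n]}$ and $Y^{[n]}$ are joined by a chain of dominant rational maps between manifolds of $\Kn$-type whose degrees are $2n$-th powers. Every isogeny is induced by such a chain.
\end{corollary}

\begin{proof}
The integer $n-1$ is squarefree and the class $D - a\delta$ is isotropic, so Theorem \ref{thm:main} applies to $X^{[n]}$ and $Y^{[n]}$. The converse follows from Lemma \ref{lem:pullback}.
\end{proof}

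\subsection{Integral isogenies}\label{sec:integral}

For the rest of the paper we take $n=1$, so that $\Lambda_0 = U^2 \oplus E_8^2$. We call an isogeny $\varphi$ \emph{integral} if $\varphi(T(X)) \subset T(Y)$. Its \emph{index} is the order of the quotient $T(Y)/\varphi(T(X))$, which need not be cyclic.

\begin{theorem}\label{thm:integral}
Let $X$ be a K3 surface which has an elliptic fibration with a section, let $Y$ be a projective K3 surface, and let $\varphi \colon T(X)_{\bQ} \to T(Y)_{\bQ}$ be an integral isogeny of index $N$. Then there is a dominant rational map $f \colon X \dashrightarrow Y$ of degree $N^2$ such that $f^* = N\varphi^{-1}$ on $T(Y)$.
\end{theorem}

\begin{proof}
The fibre and the section span a copy of $U$ in $\NS(X)$, so $T(X)$ embeds primitively into $U^{\perp} \cong \Lambda_0$. Use $\varphi$ to regard $T(X)$ as a sublattice of $T(Y)$, and let $\sigma$ denote the common class of their symplectic forms. Choose lattices
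\[T(X) = T_0 \subset T_1 \subset \cdots \subset T_k = T(Y)\]
such that $T_i/T_{i-1}$ is cyclic, of order $N_i$ say.

By Lemma \ref{lem:nikulin}(2), each $T_i$ embeds primitively into $\Lambda_0$. So there is a projective K3 surface $X_i$ with an identification $T(X_i) = T_i$ under which $\sigma$ is a symplectic form; we take $X_0 = X$ and $X_k = Y$. By Lemma \ref{lem:nikulin}(3) and Theorem \ref{thm:torelli}(3), any two surfaces with this property are related by an isomorphism which preserves $\sigma$ up to sign.

Fix $i \geq 1$. By this uniqueness and Lemma \ref{lem:existence}, we may identify $X_i$ with a Jacobian fibration $J$ such that $H^2(J,\bZ) = U \oplus \Lambda_0$, with $\ell \in U$ and $T(J) = T_i \subset \Lambda_0$. As $T_i$ is primitive in the unimodular lattice $\Lambda_0$, the natural map $\Lambda_0 \to \Hom(T_i,\bZ/N_i\bZ)$ is onto. There is thus a vector $\beta \in \Lambda_0$ with
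\[T_{i-1} = \{x \in T_i : \langle x,\beta\rangle \equiv 0 \pmod{N_i}\}.\]

Set $b := \beta/N_i$ and $t := \langle \sigma,b\rangle$. The twist $J_t$ has symplectic form $\sigma_t = E_b(\sigma)$, so its transcendental lattice is the set of integral vectors in $E_b(T_i \otimes \bQ)$. For $x \in T_i \otimes \bQ$, the vector $E_b(x) = x + \langle x,b\rangle\ell$ is integral if and only if $x \in T_{i-1}$. Hence $E_b$ identifies $T_{i-1}$ with $T(J_t)$, and $J_t \cong X_{i-1}$ by uniqueness. Proposition \ref{prop:twist} now gives a map $X_{i-1} \dashrightarrow X_i$ of degree $N_i^2$ which pulls $\sigma$ back to $\pm N_i\sigma$.

The composition of these maps has degree $N^2$ and pulls $\sigma$ back to $\pm N\sigma$. The sign can be corrected by composing with fibrewise inversion on $X$, which acts on $\sigma$ as $-1$.
\end{proof}

\begin{remark}
If the quotient $T(Y)/\varphi(T(X))$ is cyclic, then the degree $N^2$ is as small as possible. Indeed, suppose that $f^* = c\,\varphi^{-1}$ for some dominant rational map $f$ and some $c \in \bQ$. By Lemma \ref{lem:pullback}, we have $\deg(f) = c^2$ and $c\,T(Y) \subset \varphi(T(X))$, so $c$ is an integer divisible by $N$.
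\end{remark}

\begin{corollary}\label{cor:cover}
Let $X$ be a projective K3 surface with $\rho(X) \geq 12$, and let $\varphi_i \colon T(X)_{\bQ} \to T(Y_i)_{\bQ}$ be finitely many isogenies. Then there is a projective K3 surface $Z$ with dominant rational maps to $X$ and to every $Y_i$, such that the chain $X \dashleftarrow Z \dashrightarrow Y_i$ induces $\varphi_i$.
\end{corollary}

\begin{proof}
The lattice $T := T(X) \cap \bigcap_i \varphi_i^{-1}(T(Y_i))$ has finite index in $T(X)$ and has rank at most $10$. By Lemma \ref{lem:nikulin}(1), it embeds primitively into $\Lambda_0$. Lemma \ref{lem:existence} then gives a Jacobian fibration $Z$ whose transcendental lattice is Hodge isometric to $T$. Apply Theorem \ref{thm:integral} to the inclusions of $T$ into $T(X)$ and into each $T(Y_i)$.
\end{proof}

\subsection{Multipliers $2$, $3$, and $6$}\label{sec:multipliers}

Finally, Corollary \ref{cor:elliptic} can be combined with quotients by symplectic automorphisms to realise some multipliers which are not squares. Varesco \cite{Var23} used such quotients in the same way to construct algebraic cycles.

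\begin{proposition}\label{prop:multipliers}
Let $\varphi \colon T(X)_{\bQ} \to T(Y)_{\bQ}$ be a Hodge similarity of multiplier $d$ between projective K3 surfaces. Suppose that either $d = 2$ and $\rho(X) \geq 11$, or $d \in \{3,6\}$ and $\rho(X) \geq 15$. Then $\varphi$ is induced by a chain of dominant rational maps between K3 surfaces.
\end{proposition}

\begin{proof}
It is enough to find one chain starting from $X$ which induces a similarity $\psi$ of multiplier $d$, for then Corollary \ref{cor:elliptic} applies to the isogeny $\varphi \circ \psi^{-1}$. The Picard rank is constant along a chain, so the case $d=6$ follows from the other two. We assume from now on that $d \in \{2,3\}$.

Let $\gamma$ be the isometry of $U^3 \oplus E_8^2$ induced by a symplectic automorphism of order $d$ on some K3 surface, and let $I$ be its invariant lattice. By \cite{Nik80}, the signature of $I$ is $(3,11)$ if $d=2$ and $(3,7)$ if $d=3$, and $I^{\perp}$ contains no vector of square $-2$.

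By our assumption on $\rho(X)$, the space $T(X)_{\bR}$ embeds into $I_{\bR}$, and $\rank(I) - \rank(T(X)) \geq 3$. This inequality guarantees an embedding over every $\bQ_p$. So, by the Hasse-Minkowski theorem, $T(X)_{\bQ}$ embeds isometrically into $I_{\bQ}$. Let $X'$ be a K3 surface whose symplectic form is the image of $\sigma_X$. It is projective and isogenous to $X$, and so is joined to $X$ by a chain of maps of square degree.

Let $\kappa$ be a very general vector of positive square in $(I \cap \NS(X')) \otimes \bR$. Any class in $\NS(X')$ which is orthogonal to $\kappa$ is orthogonal to all of $I$, so does not have square $-2$. After changing the marking of $X'$ by a sign and by reflections in $(-2)$-curves, we may thus assume that $\kappa$ is a K\"ahler class.

As $\gamma$ fixes $\kappa$ and the symplectic form, the Torelli theorem shows that it is induced by a symplectic automorphism of $X'$ of order $d$. The minimal resolution of the quotient is a K3 surface $X''$, and the quotient map $X' \dashrightarrow X''$ has degree $d$. By Lemma \ref{lem:pullback}, the resulting chain from $X$ to $X''$ induces a similarity of multiplier $d$.
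\end{proof}

\end{document}
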